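\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{chngcntr}
\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{note}{Note}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\famX}{\mathscr{X}}
\newcommand{\famD}{\mathscr{D}}
\newcommand{\famV}{\mathscr{V}}
\newcommand{\shO}{\mathscr{O}}
\newcommand{\shH}{\mathscr{H}}
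\newcommand{\shB}{\mathcal{B}}
\newcommand{\shC}{\mathcal{C}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shG}{\mathcal{G}}
\newcommand{\shK}{\mathcal{K}}
\newcommand{\shN}{\mathcal{N}}
\newcommand{\shT}{\mathcal{T}}
\newcommand{\cond}{\mathfrak{c}}
\newcommand{\pure}{\mathrm{pure}}
\newcommand{\abs}{\mathrm{abs}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NF}{NF}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Jacobi inversion for large families of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Poincar\'e's existence theorem for families of threefolds of large degree in $\PP^4$ whose codimension is at most a fixed fraction of the dimension of the linear system: up to torsion, every admissible normal function on such a family comes from an algebraic cycle. The group of normal functions is the group of divisor classes on one auxiliary surface, modulo the classes that extend to an ambient threefold. As a consequence, the Abel--Jacobi image of the Griffiths group has finite rank for all threefolds outside a countable union of subvarieties of proportionally large codimension. Similar results hold in every odd dimension. They follow from a version of M.~Nori's connectivity theorem for arbitrary subvarieties of a linear system, in which a subvariety of small degree is removed. This version also proves a conjecture of A.~Otwinowska in even degrees.
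\end{abstract}

\maketitle

\section{Overview}

\subsection{Introduction}

Lefschetz proved the $(1,1)$-theorem in two steps. A primitive Hodge class on a surface gives a normal function on a pencil of curves, and by Poincar\'e's existence theorem, every normal function comes from an algebraic cycle. The first step works in any dimension. The second rests on Jacobi inversion, and P.~Griffiths \cite{Griffiths} showed that the Abel--Jacobi map of a threefold with $h^{3,0} \neq 0$ is far from surjective. The Hodge conjecture predicts that the second step is nevertheless true.

\begin{conjecture} \label{conj:P}
Let $\famX \to B$ be a smooth projective family over a smooth algebraic variety. Up to torsion and constant sections, every admissible normal function on $B$ comes from an algebraic cycle on $\famX$.
\end{conjecture}

The singularities of M.~Green and P.~Griffiths \cite{GG}, and the N\'eron models that C.~Schnell \cite{Schnell} constructed to study them, are aimed at this problem. A N\'eron model provides a space in which normal functions extend, but it does not produce cycles.

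In this paper, we produce the cycles for families of hypersurfaces with many moduli. For threefolds of degree $d$ in $\PP^4$, Conjecture~\ref{conj:P} was known over subvarieties of codimension up to about $d$, because there all normal functions are torsion. We prove it in codimension up to $\eps d^4$, where the whole linear system has dimension about $d^4/24$. In this range there are many nontrivial normal functions, and we determine all of them.

The same is true for the hypersurface sections of any smooth projective fourfold $W$, except that the Hodge classes of $W$ contribute normal functions of their own. We do \emph{not} prove that those are algebraic. Thus the Hodge conjecture for $W$ remains open, but it is the only obstruction to Conjecture~\ref{conj:P} for these families.

\subsection{Background}

Let $W$ be a smooth projective variety of dimension $n \geq 2$, with a very ample line bundle $\shO_W(1)$. Put $S_d = H^0(W, \shO_W(d))$ and $\PP_d = \lvert \shO_W(d) \rvert$. Given a morphism $B \to \PP_d$, we write $\famX_B \subseteq W_B = W \times B$ for the family of hypersurfaces, and $X_b$ for its fibers. M.~Nori \cite{Nori} proved that, for $d \gg 0$,
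\[
	H^k(W_B, \famX_B) = 0 \qquad (k \leq 2n-2)
\]
whenever $B \to \PP_d$ is smooth. His proof reduces this to a vanishing theorem for coherent cohomology, which holds because first-order deformations fill out all of $S_d$. Over a proper subvariety of $\PP_d$, they fill out only a subspace $T \subseteq S_d$, and the theorem can fail.

Our starting point is that Nori's coherent vanishing theorem has room to spare: it survives a twist of degree comparable to $d$. We spend this room on poles. If $T$ has small codimension, there is a form $P$ of small degree $t$ such that
\[
	P \cdot S_d \subseteq S_t \cdot T.
\]
After dividing by $P$, the given family therefore has as many first-order deformations as the full one. Nori's theorem then holds on the complement of the divisor $P = 0$. All the new cohomology is supported on that divisor, where the Lefschetz $(1,1)$-theorem can be applied.

\subsection{Summary of the main results}

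The main technical result is the following connectivity theorem. The members of the family are allowed to be singular.

\begin{theoremA} \label{thm:A}
There are constants $\eps > 0$ and $d_0$, depending only on $W$ and $\shO_W(1)$, with the following property. Let $d \geq d_0$ and $1 \leq j \leq n$, and let $Z \subseteq \PP_d$ be an irreducible subvariety with
\[
	\codim Z \leq \eps d^{\,n+1-j}.
\]
Then there is a smooth dense open subset $Z_0 \subseteq Z$, and a family $\famD \subseteq W \times Z_0$ of complete intersections of $j$ hypersurfaces of degree less than $d$, such that for every smooth morphism $B \to Z_0$, the scheme $\famX_B - \famD_B$ is smooth and
\[
	H^k \bigl( W_B - \famD_B, \, \famX_B - \famD_B \bigr) = 0 \qquad \text{for $k \leq 2n-2$.}
\]
If $2j \leq n$ and the general member of $Z$ is smooth, one can arrange that every $X_b$ is smooth and meets the fiber $D_b$ of $\famD$ properly.
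\end{theoremA}

From now on, $\eps$ and $d_0$ denote these constants, and $d \geq d_0$. Suppose that $n = 2m \geq 4$ and that the $X_b$ are smooth. Let $\shH$ be the variation of Hodge structure of weight $-1$ with fibers $H^{2m-1}(X_b)/H^{2m-1}(W)$, twisted by $\ZZ(m)$. Let $\zeta$ be an integral Hodge class of degree $2m$ on $W$, and let $z$ be a cycle of codimension $m$ on $\famX_B$, with $\zeta\vert_{X_b} + [z_b] = 0$. Such a pair has a normal function $\nu_{\zeta,z}$ for $\shH$ (see \S\ref{subsec:nf}). For $z = 0$, it is the normal function of a primitive Hodge class. For $\zeta = 0$, it is given by the Abel--Jacobi map.

\begin{theoremA} \label{thm:B}
Let $n = 2m \geq 4$. Let $B \to \PP_d$ be a family of smooth hypersurfaces over a smooth connected variety, whose image has codimension at most $\eps d^{\,m+2}$. Then every admissible normal function for $\shH$ has a nonzero multiple of the form $\nu_{\zeta,z}$.

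In particular, if the Hodge conjecture holds in codimension $m$ on $W$, then every admissible normal function for $\shH$ has a nonzero multiple that comes from an algebraic cycle.
\end{theoremA}

In projective space, Abel's theorem holds as well, and so we can compute the rational vector space $\NF(B)$ of admissible normal functions. Take $j = m-1$ in Theorem~\ref{thm:A}, and put $\famV = \famX \cap \famD$. The fibers of $\famV$ have dimension $m$, and those of $\famD$ have dimension $m+1$.

\begin{theoremA} \label{thm:C}
Let $W = \PP^{2m}$ with $m \geq 2$. Let $Z \subseteq \PP_d$ be an irreducible subvariety of codimension at most $\eps d^{\,m+2}$ whose general member is smooth. For every smooth morphism $B \to Z_0$ with $B$ connected, the Abel--Jacobi map induces an isomorphism
\[
	\coker \bigl( \CH_m(D_K) \to \CH_{m-1}(V_K) \bigr) \xrightarrow{\ \sim\ } \NF(B).
\]
Here $D_K$ and $V_K$ are the fibers of $\famD$ and $\famV$ over the field $K = \CC(B)$.
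\end{theoremA}

This determines the image of the Abel--Jacobi map on individual hypersurfaces.

\begin{theoremA} \label{thm:D}
Let $X \subseteq \PP^{2m}$ be a smooth hypersurface of degree $d$, with $m \geq 2$. Assume that $[X]$ lies on no subvariety of $\PP_d$ that is defined over $\Qb$ and has codimension greater than $\eps d^{\,m+2}$. Then there is a closed subset $V \subseteq X$ of pure dimension $m$ such that, up to torsion, the image of
\[
	\CH^m(X)_{\mathrm{hom}} \to J^{2m-1}(X)
\]
is generated by the homologically trivial cycles supported on $V$. In particular, the image of the Griffiths group in $J^{2m-1}(X)/J_{\mathrm{alg}}$ has finite rank.
\end{theoremA}

Here $J_{\mathrm{alg}}$ is the image of the algebraically trivial cycles. Theorem~\ref{thm:A} has two further consequences, which are proved in \S\ref{subsec:total}. One is the Hodge conjecture in codimension two for total spaces of large families, relative to the ambient space. The other is the even-degree case of \cite[Conjecture~2]{O1}.

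The constant $\eps$ is explicit but very small, and our results say nothing about pencils. For threefolds, the order of magnitude $d^4$ is the right one: the examples in Part~\ref{sec:examples} show that Theorems~\ref{thm:A} and~\ref{thm:D} fail on some families whose dimension is a positive fraction of $\dim \PP_d$.

\subsection{History of the problem}

S.~Zucker \cite{Zucker} proved the Hodge conjecture for cubic fourfolds by Lefschetz's method, in a case where Jacobi inversion holds on each fiber. Once $h^{3,0} \neq 0$, the Abel--Jacobi image can be complicated: H.~Clemens \cite{Clemens} showed that it has infinite rank on the very general quintic threefold. In degree $d \geq 6$, M.~Green \cite{Green} and C.~Voisin proved that it is torsion on the very general hypersurface in $\PP^4$. Nori's theorem \cite{Nori} is a far-reaching extension of their result.

The closest earlier work is by A.~Otwinowska. In \cite{O1}, she found the asymptotically optimal codimension in which Nori's theorem holds without removing anything. For the cohomology group that contains normal functions on hypersurfaces of dimension $2m-1$, this is $d^{\,m-1}/(m-1)!$. She conjectured that, up to any fixed multiple of this bound, the new classes are algebraic. The range in Theorem~\ref{thm:B} is larger by a factor of order $d^3$. In \cite{O2}, she proved the algebraicity of monodromy-invariant Hodge classes on the fibers, in a range of small codimension. Her proof studies the ideals attached to one class, and their elements of small degree.

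Several ideas below are borrowed. Looking for forms of small degree in an ideal with small Hilbert function is the theme of \cite{O2}. The use of Castelnuovo--Mumford regularity, and the passage from half of the Hodge filtration to all of cohomology, are Nori's. Our way of bounding the order of poles is dual to the comparison of filtrations by P.~Deligne and A.~Dimca \cite{DD}. The new ingredient is the factorization in Lemma~\ref{lem:factor}, which treats all classes and all base changes at once.

\subsection{Conventions}

Varieties are complex and quasi-projective. Cohomology and Chow groups have rational coefficients unless stated otherwise. Sheaf cohomology is taken in the analytic topology. For a smooth variety $Y$, we write $H^k_{\pure}(Y)$ for the part of $H^k(Y)$ of lowest weight $k$; it is the image of the cohomology of any smooth compactification \cite{Deligne}. We put $R = \Sym S_1$ and $v = \dim S_1 - 1$, so that $W \subseteq \PP^v$, and we take $d_0$ large enough that $R_d \to S_d$ is onto for $d \geq d_0$.

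\section{The connectivity theorem}

\subsection{Conductors}

Let $B$ be a smooth connected affine variety, and let $F \in S_d \otimes \shO(B)$ be the equation of a family of hypersurfaces. Let $\shT \subseteq S_d \otimes \shO(B)$ be the $\shO(B)$-submodule generated by $F$ and its derivatives along vector fields on $B$.

\begin{definition}
A nonzero element $P \in S_t \otimes \shO(B)$ is a \emph{conductor} of degree $t$ if $P \cdot S_d \subseteq S_t \cdot \shT$.
\end{definition}

The product of a conductor with a nonzero form is a conductor. So is its pullback along a smooth morphism of affine varieties, because vector fields lift. To find conductors, we use a weak form of Macaulay's theorem.

\begin{lemma} \label{lem:growth}
Let $N$ be a graded $R$-module generated by finitely many elements of degree $0$. Then $\dim N_i / \dim R_i$ is a nonincreasing function of $i$.
\end{lemma}

\begin{proof}
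Write $N$ as a quotient of a free module generated in degree $0$, and replace the relations by their initial submodule. This reduces us to $N = R/I$, with $I$ a monomial ideal. Give each pair of monomials $(x^a, x_k x^a)$ the weight $a_k + 1$. The pairs that start at a given monomial of degree $i$ have total weight $i+v+1$. Those that end at a given monomial of degree $i+1$ have total weight $i+1$. Hence
\[
	(i+v+1) \dim I_i \leq (i+1) \dim I_{i+1},
\]
with equality for $I = R$.
\end{proof}

\begin{lemma} \label{lem:cond}
Let $T \subseteq S_d$ be a subspace of codimension $c$, and let $1 \leq t \leq d$. Then $\cond = \{ P \in S_t \mid P \cdot S_d \subseteq S_t \cdot T \}$ has codimension at most $c\,(d/t)^v$ in $S_t$.
\end{lemma}

\begin{proof}
Let $N_0 \subseteq S_{d+t}^{\vee}$ be the annihilator of $S_t \cdot T$. Under contraction, it generates a graded $R$-module $N$, with $N_i \subseteq S_{d+t-i}^{\vee}$. The space $N_t \subseteq S_d^{\vee}$ annihilates $T$, and so $\dim N_t \leq c$. The annihilator of $N_d \subseteq S_t^{\vee}$ is exactly $\cond$. By Lemma~\ref{lem:growth},
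\[
	\codim \cond = \dim N_d \leq c \, \frac{\dim R_d}{\dim R_t} \leq c\,(d/t)^v. \qedhere
\]
\end{proof}

We now fix $\eps = 1/\bigl( n! \, (8n^3)^{n+v} \bigr)$, and require that $d_0 \geq 4n^3$.

\begin{proposition} \label{prop:exist}
Let $Z$ and $j$ be as in Theorem~\ref{thm:A}, and put $t = \lfloor d/4n^3 \rfloor$. Over a smooth affine dense open subset $Z_0 \subseteq Z$, there are conductors $P_1, \dotsc, P_j$ of degree $t$ whose common zero locus $\famD$ has codimension $j$ in every fiber. If $2j \leq n$ and the general member of $Z$ is smooth, one can arrange that every $X_b$ is smooth and meets $D_b$ properly.
\end{proposition}

\begin{proof}
Choose $Z_0$ smooth and affine, such that the family has an equation $F$ over $Z_0$. The fiber $T_b$ of $\shT$ is the affine tangent space to $Z$ at $b$. Let $\cond_b \subseteq S_t$ be the space in Lemma~\ref{lem:cond} for $T = T_b$. After shrinking $Z_0$, the spaces $S_t \cdot T_b$ and $\cond_b$ form vector bundles. Since $Z_0$ is affine, every nonzero element of $\cond_b$ is then the value of a conductor.

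Fix a point $b$, and put $e = n+1-j$. Because $t \geq d/8n^3$, we have
\begin{equation} \label{eq:hilbert}
	\codim \cond_b \leq \eps d^e (8n^3)^v \leq \frac{t^e}{e!} < \binom{t+e}{e}.
\end{equation}
A subvariety of dimension $e$ imposes at least $\binom{t+e}{e}$ conditions on forms of degree $t$, by Noether normalization. The base locus of $\cond_b$ therefore has dimension at most $n-j$.

Now let $X_b$ be smooth and $2j \leq n$, and consider an irreducible subvariety $Y \subseteq X_b$ of dimension $n-j = e-1$. Its class has degree $2j-2 < \dim X_b$. By the Lefschetz hyperplane theorem, it is the restriction of an integral class on $W$, and so $\deg Y$ is divisible by $d$. A general linear projection maps $Y$ onto a hypersurface of degree $\deg Y > t$ in $\PP^e$. Hence $Y$ also imposes at least $\binom{t+e}{e}$ conditions. By \eqref{eq:hilbert}, the base locus of $\cond_b$ meets $X_b$ in dimension at most $n-j-1$.

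It follows that $j$ general elements of $\cond_b$ have the required properties at $b$. Extend them to conductors, and shrink $Z_0$ once more.
\end{proof}

\begin{note}
If $W$ and $Z$ are defined over an algebraically closed subfield of $\CC$, this construction can be carried out over that subfield.
\end{note}

\subsection{Logarithmic forms and a factorization}

In this section and the next, $B$ is smooth, connected and affine, and $P$ is a conductor of degree $t$ for $F$. Put $Y = W \times B$ and $\ell = \dim Y$. Let $L$ be the pullback of $\shO_W(d)$ to $Y$. Let $\famX$ and $\famD$ be the divisors of $F$ and $P$, and put $U = Y - \famD$.

Let $\shE$ be the bundle of differential operators of order at most one on $L$. It is an extension of $T_Y$ by $\shO_Y$. Since $L$ comes from $W$, differential operators of order at most one on $B$ define sections of $\shE$. Consider the two maps
\[
	e \colon \shE \to L, \quad e(\xi) = \xi F, \qquad \text{and} \qquad \ev \colon R_d \otimes \shO_Y \to L.
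\]
For $G$ in a basis of $R_d$, write $PG = \sum A_{\alpha} \, \xi_{\alpha} F$, where $A_{\alpha} \in S_t$ and the $\xi_{\alpha}$ are operators of order at most one on $B$. Setting $\psi(G) = \sum (A_{\alpha}/P) \, \xi_{\alpha}$, we get a map
\begin{equation} \label{eq:psi}
	\psi \colon R_d \otimes \shO_Y \to \shE(\famD) \qquad \text{with} \qquad e \circ \psi = \ev.
\end{equation}
In particular, $e$ is surjective over $U$. This says that $\famX \cap U$ is smooth.

If $f$ is a local equation for $\famX$, the sheaves
\[
	\shG^q = \Omega_Y^q + \frac{df}{f} \wedge \Omega_Y^{q-1} \subseteq \Omega_Y^q(\famX)
\]
are independent of the choice of $f$. They are coherent, and they form a complex that restricts to $\Omega_U^{\bullet}(\log \famX)$ on $U$. Let $\shB_i \subseteq \bigwedge^i \shE$ be the image of the contraction $\iota_e \colon \bigwedge^{i+1} \shE \otimes L^{-1} \to \bigwedge^i \shE$.

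\begin{lemma}
We have $\shG^{\ell-i} \simeq \omega_Y \otimes L \otimes \shB_i$.
\end{lemma}

\begin{proof}
Identify $\Omega_Y^{\ell-i}(\famX)$ with $\omega_Y \otimes L \otimes \bigwedge^i T_Y$. Locally, $\shG^{\ell-i}$ then corresponds to
\[
	f \cdot \textstyle\bigwedge^i T_Y + \iota_{df} \bigwedge^{i+1} T_Y.
\]
In a local trivialization of $L$, we have $\shE = \shO_Y \oplus T_Y$ and $e = (f, df)$. The symbol map $\bigwedge^i \shE \to \bigwedge^i T_Y$ therefore takes $\shB_i$ onto the displayed sheaf. It is injective on $\shB_i$ outside $\famX$, where $\ker e \simeq T_Y$. Since $\shB_i$ is torsion-free, it is injective on $\shB_i$ everywhere.
\end{proof}

Now put $\shE' = \shE \oplus (R_d \otimes \shO_Y)$. The map $e' = e + \ev \colon \shE' \to L$ is surjective, and so its kernel $\shK$ is a vector bundle.

\begin{lemma} \label{lem:factor}
The inclusion $\shB_i \subseteq \shB_i \bigl( (i+1)\famD \bigr)$ factors through $\bigwedge^i \shK$.
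\end{lemma}

\begin{proof}
The Koszul complex of $e'$ is exact, and so $\bigwedge^i \shK$ is the image of $\iota_{e'}$. The inclusion $\shE \subseteq \shE'$ thus gives a map $\shB_i \to \bigwedge^i \shK$. By \eqref{eq:psi}, the map $\rho = \mathrm{id} + \psi \colon \shE' \to \shE(\famD)$ satisfies $e \circ \rho = e'$. For a local section $u$ of $\bigwedge^{i+1} \shE' \otimes L^{-1}$, we therefore have
\[
	\bigl( \textstyle\bigwedge^i \rho \bigr) (\iota_{e'} u) = \iota_e \Bigl( \bigl( \bigwedge^{i+1} \rho \bigr)(u) \Bigr) \in \shB_i \bigl( (i+1) \famD \bigr).
\]
This is the second map. The composition is the inclusion, because $\rho$ is the identity on $\shE$.
\end{proof}

The advantage of $\shK$ is that its cohomology is controlled independently of the family. Write $\shK_b$ for its restriction to $W \times \{b\}$.

\begin{lemma} \label{lem:regular}
There is an integer $r$, depending only on $W$ and $\shO_W(1)$, such that
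\[
	H^q \bigl( W, \, \omega_W \otimes \textstyle\bigwedge^i \shK_b (s) \bigr) = 0 \qquad \text{for $q > 0$, $i \leq 2n$ and $s \geq r$.}
\]
\end{lemma}

\begin{proof}
Let $M$ be the kernel of $R_d \otimes \shO \to \shO(d)$ on $\PP^v$. The defining sequence shows that $M$ is $1$-regular. The bundle $\shK_b$ is an extension of $\shE\vert_{W \times \{b\}}$ by $M\vert_W$. Hence it has a filtration whose quotients are copies of $M\vert_W$, $T_W$ and $\shO_W$. Since $\bigwedge^i \shK_b$ is a direct summand of $\shK_b^{\otimes i}$, it suffices to treat the sheaves $\omega_W \otimes T_W^{\otimes a} \otimes M^{\otimes a'}$ with $a, a' \leq 2n$.

Choose $r_1$ such that the sheaves $\omega_W \otimes T_W^{\otimes a}$ with $a \leq 2n$ are $r_1$-regular on $\PP^v$. The tensor product of a $k$-regular coherent sheaf and a $k'$-regular vector bundle on $\PP^v$ is $(k+k')$-regular \cite[Proposition~1.8.9]{Lazarsfeld}. So $r = r_1 + 2n$ works.
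\end{proof}

We add the requirement $d_0 \geq 4r$. Together, the last three lemmas give the following.

\begin{corollary} \label{cor:kill}
Suppose that $t \leq d/4n^2$, that $0 \leq i \leq 2n$, and that $s+i+1 \leq 3n^2$. Then the map
\[
	H_c^q \Bigl( Y, \, \shG^{\ell-i} \bigl( -(s+i+1) \famD \bigr) \Bigr) \to H_c^q \bigl( Y, \, \shG^{\ell-i}(-s\famD) \bigr)
\]
is zero for every $q > \dim B$.
\end{corollary}

\begin{proof}
The inclusion of sheaves factors through the vector bundle
\[
	\shN = \omega_Y \otimes L \otimes \textstyle\bigwedge^i \shK \bigl( -(s+i+1)\famD \bigr).
\]
We have $d - (s+i+1)t \geq d/4 \geq r$, and so $\shN$ has no higher cohomology on the fibers of the projection $Y \to B$. Thus $H_c^q(Y, \shN)$ is the compactly supported cohomology of a vector bundle on $B$. By the Dolbeault resolution, it vanishes for $q > \dim B$.
\end{proof}

\subsection{Proof of the connectivity theorem}

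We keep the notation of the previous section.

\begin{proposition} \label{prop:vanishing}
If $P$ is a conductor of degree $t \leq d/4n^2$, then $H^k(U, \famX \cap U) = 0$ for $k \leq 2n-2$.
\end{proposition}

\begin{proof}
Put $H = H^k(U, \famX \cap U; \CC)$ and $p = \max(0, k-n+1)$. It suffices to show that $F^p H = 0$. This is clear if $p = 0$. Otherwise, every Hodge type $(a,a')$ that occurs in $H$ satisfies $a, a' \leq k-n$, by symmetry. But $U$ and $\famX \cap U$ are smooth, and so $H$ has weights at least $k-1$. If $H \neq 0$, we get $k-1 \leq 2(k-n)$, contrary to $k \leq 2n-2$.

Let $\eta \in F^p H$. The wedge product and Poincar\'e duality on $U$ give a perfect pairing between $H$ and $\HH_c^{2\ell-k} \bigl( U, \Omega_U^{\bullet}(\log \famX) \bigr)$. We show that $\eta$ pairs to zero with every class $\gamma$ in the second space.

For $a \geq 1$, define a subcomplex $\shG_a^{\bullet} \subseteq \shG^{\bullet}$ by
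\[
	\shG_a^{\ell-i} = \shG^{\ell-i} \bigl( -(a+i) \famD \bigr).
\]
All of these restrict to $\Omega_U^{\bullet}(\log \famX)$ on $U$. Extension by zero therefore gives compatible classes $\gamma_a \in \HH_c^{2\ell-k}(Y, \shG_a^{\bullet})$.

\smallskip
\emph{Step 1: the class $\gamma_1$ comes from the subcomplex $\shG_1^{>\ell-p}$.}
Put $a_p = 1$, and $a_{i+1} = a_i + i + 1$ for $p \leq i \leq k$. There are at most $n$ such values of $i$, and so
\[
	a_{i+1} + i \leq 1 + n(2n-1) + (2n-2) \leq 3n^2.
\]
We show by descending induction on $i$, from $k+1$ to $p$, that $\gamma_{a_i}$ comes from $\shG_{a_i}^{>\ell-i}$.

An algebraic coherent sheaf on $Y$ has a finite resolution by vector bundles, and so it has no compactly supported cohomology in degrees above $\ell$. This settles the case $i = k+1$. Now suppose that $\gamma_{a_{i+1}}$ lifts to $\shG_{a_{i+1}}^{\geq \ell-i}$, where $p \leq i \leq k$. The lifting has a leading term in $H_c^{\ell-k+i} \bigl( Y, \shG_{a_{i+1}}^{\ell-i} \bigr)$, and
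\[
	\ell - k + i = \dim B + (n-k+i) > \dim B.
\]
By Corollary~\ref{cor:kill} with $s = a_i + i$, the leading term becomes zero in the cohomology of $\shG_{a_i}^{\ell-i}$. Hence $\gamma_{a_i}$ comes from $\shG_{a_i}^{>\ell-i}$.

\smallskip
\emph{Step 2: the pairing of $\eta$ and $\gamma$ is zero.}
Choose a smooth compactification $\bar{Y}$ of $U$ that maps to a compactification of $Y$. We may assume that the boundary, together with the closure of $\famX \cap U$, is a simple normal crossing divisor. Let $\pi \colon \tilde{Y} \to Y$ be the part of $\bar{Y}$ over $Y$. The map $\pi$ is proper. Let $E = \tilde{Y} - U$ be the reduced preimage of $\famD$, let $\tilde{\famX}$ be the closure of $\famX \cap U$ in $\tilde{Y}$, and put
\[
	\shC^{\bullet} = \Omega_{\tilde{Y}}^{\bullet} \bigl( \log (E + \tilde{\famX}) \bigr)(-\tilde{\famX}).
\]
The analogous complex on $\bar{Y}$ computes $H$, and its truncations compute the Hodge filtration \cite{Deligne}. By restriction, $\eta$ comes from a class $\tilde{\eta} \in \HH^k(\tilde{Y}, \shC^{\geq p})$.

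The zero set of $\pi^{\ast} F$ lies in $E \cup \tilde{\famX}$, and $\pi^{\ast} P$ vanishes along $E$. Hence sections of $\shG_1^{\bullet}$ pull back to sections of $\Omega_{\tilde{Y}}^{\bullet} \bigl( \log(E + \tilde{\famX}) \bigr)(-E)$. Their wedge products with sections of $\shC^{\bullet}$ are holomorphic, and so we have a morphism of complexes
\[
	\shC^{\geq p} \otimes_{\CC} \pi^{-1} \shG_1^{\bullet} \to \Omega_{\tilde{Y}}^{\bullet}.
\]
It extends the wedge product on $U$. The pairing of $\eta$ and $\gamma$ is therefore the integral over $\tilde{Y}$ of $\tilde{\eta} \cup \pi^{\ast} \gamma_1 \in H_c^{2\ell}(\tilde{Y}, \CC)$. But the morphism vanishes on $\shC^{\geq p} \otimes \pi^{-1} \shG_1^{>\ell-p}$, for reasons of degree. By Step~1, the integral is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $Z_0$, $P_1, \dotsc, P_j$ and $\famD$ from Proposition~\ref{prop:exist}. Given a smooth morphism $B \to Z_0$, cover $B$ by finitely many connected affine open sets $B_{\alpha}$. Then $W_B - \famD_B$ is covered by the open sets $\{ P_i \neq 0 \} \subseteq W \times B_{\alpha}$. Every nonempty intersection of these is the complement of a product of distinct $P_i$, over a connected affine base. Such a product is a conductor of degree at most $n \lfloor d/4n^3 \rfloor \leq d/4n^2$. So Proposition~\ref{prop:vanishing} applies to all the intersections, and the theorem follows from the Mayer--Vietoris spectral sequence. The smoothness of $\famX_B - \famD_B$ follows from \eqref{eq:psi}.
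\end{proof}

\subsection{Cycles on the total space} \label{subsec:total}

Let $B \to Z_0$ be smooth, with $Z_0$ and $\famD$ as in Theorem~\ref{thm:A}. Let $\bar{B}$ be a smooth projective compactification of $B$.

\begin{lemma} \label{lem:pure}
Let $X'$ be a smooth variety over $W \times \bar{B}$ that contains $\famX_B - \famD_B$ as an open subset, with complement $V'$ of pure codimension $i \geq 1$. Let $\bar{V}$ be a smooth projective compactification of a resolution of $V'$. Then for $k \leq 2n-3$, pullback and Gysin map give a surjection
\[
	H^k(W \times \bar{B}) \oplus H^{k-2i}(\bar{V})(-i) \to H^k_{\pure}(X').
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:A}, the map $H^k(W_B - \famD_B) \to H^k(\famX_B - \famD_B)$ is onto. By strictness, it is onto on the parts of weight $k$. So after subtracting a class from $W \times \bar{B}$, an element of $H^k_{\pure}(X')$ vanishes outside $V'$. By strictness again, it then comes from the part of weight $k$ in $H^k_{V'}(X')$. This is the lowest weight in a Borel--Moore homology group of $V'$, and that part is the image of the cohomology of $\bar{V}$ \cite[\S7]{Jannsen2}.
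\end{proof}

The Hodge structures in the lemma are pure and polarizable. Hence every Hodge class on the right is the image of a Hodge class on the left.

\begin{corollary}
Let $n \geq 4$. Let $Z \subseteq \PP_d$ be irreducible of codimension at most $\eps d^n$, with general member reduced and irreducible. Let $B \to Z$ be dominant, with $B$ smooth and connected. If the Hodge conjecture holds in codimension two on $W \times \bar{B}$, then it holds in codimension two on every smooth projective variety birational to $\famX_B$.
\end{corollary}

\begin{proof}
By the Lefschetz $(1,1)$-theorem, the assertion is birationally invariant. So we may assume that $B \to Z_0$ is smooth, where $j = 1$, and that all $X_b$ are reduced and irreducible. Since $D_b$ has degree less than $d$, it does not contain $X_b$. Choose a smooth projective $X'$ in which $\famX_B - \famD_B$ is the complement of a divisor. Now apply Lemma~\ref{lem:pure} with $k = 4$, and the $(1,1)$-theorem on $\bar{V}$.
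\end{proof}

For even degrees, \cite[Conjecture~2]{O1} is the following statement in the range $c \leq b\,d^{\,n-m-1}/(n-m-1)!$, with $b$ fixed and $d \gg 0$.

\begin{corollary}
Let $0 \leq m \leq n-2$. Let $B$ be smooth, and let $B \to \PP_d$ be a morphism whose differential has corank at most $c$ at every point, such that $\famX_B$ is smooth. If $c + n \leq \eps d^{\,n-m}$, then $H^{2m}(\famX_B)$ is spanned by algebraic classes and by the image of $H^{2m}(W_B)$.
\end{corollary}

\begin{proof}
We show that the boundaries of algebraic classes span $H^{2m+1}(W_B, \famX_B)$. We may assume that $B$ is connected. A subvariety of codimension $i \leq m+1$ in $B$ has an image of codimension at most $c+i$ in $\PP_d$. By noetherian induction, we can therefore stratify $B$ by smooth connected subvarieties $S$ so that each stratum of codimension at most $m+1$ is smooth over a set $Z_0$ as in Theorem~\ref{thm:A}, with $j = m+1$.

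We claim that removing a closed stratum $S$ of codimension $i \geq 1$ is injective on $H^{2m+1}(W_B, \famX_B)$. For a closed subset of $W_B$ of codimension at least $m+2$, the cohomology of the pair with supports in it vanishes in degrees up to $2m+2$. This proves the claim for $i \geq m+2$. For smaller $i$, it allows us to remove $\famD_S$. Outside $\famD_S$, the subvarieties $W_S$ and $\famX_B$ are transverse. The cohomology with supports in $W_S$ is then
\[
	H^{2m+1-2i}(W_S - \famD_S, \, \famX_S - \famD_S) = 0,
\]
and the claim follows.

Cycles extend by taking closures, and so we may now replace $B$ by the open stratum. By Theorem~\ref{thm:A}, the group $H^{2m+1}(W_B, \famX_B)$ is a quotient of $H^{2m+1}_{\famD_B}(W_B, \famX_B)$. Since $\famD_B$ has codimension $m+1$ in $W_B$, the latter is a quotient of $H^{2m}_{\famD_B \cap \famX_B}(\famX_B)$. This group is spanned by the classes of the components of $\famD_B \cap \famX_B$ that have codimension $m$ in $\famX_B$.
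\end{proof}

\section{Admissible normal functions}

\subsection{Normal functions and their classes} \label{subsec:nf}

From now on, $n = 2m \geq 4$. Let $f \colon \famX_B \to B$ be a family of smooth hypersurfaces over a smooth connected variety. The lattice of $\shH$ is $R^{2m-1} f_{\ast} \ZZ(m) / H^{2m-1}(W, \ZZ(m))$ modulo torsion, and so its intermediate Jacobians are the quotients $J^{2m-1}(X_b)/J^{2m-1}(W)$. Given a pair $(\zeta, z)$ with $\zeta\vert_{X_b} + [z_b] = 0$, lift $\zeta$ to a class $\hat{\zeta}$ in the Deligne cohomology of $W$. We define $\nu_{\zeta,z}(b)$ as the image of
\[
	\hat{\zeta}\vert_{X_b} + \cl(z_b) \in J^{2m-1}(X_b).
\]
It does not depend on the lifting.

We use three standard facts \cite{Saito-MHM, Saito-ANF}; see also \cite[Chapter~8]{Voisin}.
\begin{enumerate}
\item The space $\NF(B)$ is $\Ext^1(\QQ, \shH_{\QQ})$ in the category of admissible variations. The cohomology class of a normal function gives an exact sequence
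\[
	0 \to \Ext^1_{\mathrm{MHS}} \bigl( \QQ, H^0(B, \shH_{\QQ}) \bigr) \to \NF(B) \to \Hom_{\mathrm{MHS}} \bigl( \QQ, H^1(B, \shH_{\QQ}) \bigr),
\]
in which the first term consists of the constant sections.
\item The Leray spectral sequence of $f$ degenerates, and it is compatible with mixed Hodge structures. In particular, $H^0(B, \shH_{\QQ})$ is a pure quotient of $H^{2m-1}(\famX_B)(m)$. Likewise, $H^1(B, \shH_{\QQ})$ is a quotient of the subspace $L^1 \subseteq H^{2m}(\famX_B)(m)$ of classes that vanish on the fibers.
\item The normal function $\nu_{\zeta,z}$ is admissible, and its cohomology class is the image of $\zeta\vert_{\famX_B} + [z] \in L^1$.
\end{enumerate}

\subsection{The existence theorem}

Let $Z$ have codimension at most $\eps d^{\,m+2}$, with smooth general member. Theorem~\ref{thm:A} with $j = m-1$ gives $Z_0$ and $\famD$, such that $\famV = \famX \cap \famD$ has pure codimension $m-1$ in each $X_b$.

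\begin{proposition} \label{prop:existence}
Let $B \to Z_0$ be smooth. Every admissible normal function $\nu$ on $B$ has a nonzero multiple of the form $\nu_{\zeta,z}$, with $z$ supported on $\famV_B$.
\end{proposition}

\begin{proof}
We work with rational coefficients, and clear denominators at the end. Since $2m \leq 2n-3$, Lemma~\ref{lem:pure} applies to $X' = \famX_B$ and $V' = \famV_B$ in degrees $2m-1$ and $2m$.

The mixed Hodge structure $L^1$ has weights at least $0$, and its part of weight $0$ is polarizable. The Hodge class $[\nu] \in H^1(B, \shH_{\QQ})$ therefore lifts to a Hodge class $\alpha \in L^1$. By Lemma~\ref{lem:pure}, $\alpha$ is the sum of the pullback of a Hodge class $\beta$ on $W \times \bar{B}$, and the Gysin image of a Hodge class in $H^2(\bar{V})$. By the Lefschetz $(1,1)$-theorem,
\[
	\alpha = \beta\vert_{\famX_B} + [z]
\]
for a cycle $z$ supported on $\famV_B$. Let $\zeta$ be the restriction of $\beta$ to $W \times \{b\}$. Then $\zeta\vert_{X_b} + [z_b] = 0$. The class $(\beta - \zeta)\vert_{\famX_B}$ lies in $L^1$, and its image in $H^1(B, R^{2m-1} f_{\ast} \QQ)$ comes from $H^1(B) \otimes H^{2m-1}(W)$. So it maps to zero in $H^1(B, \shH_{\QQ})$. We conclude that $[\nu] = [\nu_{\zeta,z}]$.

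It remains to treat constant sections. The pure Hodge structure $H^0(B, \shH_{\QQ})$ is a quotient of $H^{2m-1}_{\pure}(\famX_B)(m)$, and classes from $W \times \bar{B}$ map to zero in it. By Lemma~\ref{lem:pure}, the Gysin map
\[
	H^1(\bar{V})(1) \to H^0(B, \shH_{\QQ})
\]
is onto. Hence so is the induced map from $\Pic^0(\bar{V})$ to the intermediate Jacobian of $H^0(B, \shH)$. The Deligne cycle class commutes with proper pushforward and with restriction. Therefore this map takes a divisor class to the normal function of its image in $\famX_B$, which is a cycle supported on $\famV_B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $Z$ be the closure of the image of $B$. A dense open subset of $B$ is smooth over $Z_0$, and Proposition~\ref{prop:existence} applies there. Replace $z$ by its closure in $\famX_B$. By continuity, the identity between the two normal functions then holds on all of $B$. If a multiple of $\zeta$ is the class of a cycle $y$ on $W$, the corresponding multiple of $\nu_{\zeta,z}$ comes from the restriction of $y$ and a multiple of $z$.
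\end{proof}

\subsection{Abel's theorem}

Now let $W = \PP^{2m}$, and let $h$ be the hyperplane class. For a cycle $z$ of codimension $m$ on $\famX_B$, we write $\nu_z \in \NF(B)$ for the normal function of $z - (\deg z_b / d) \, h^m$. This defines the map in Theorem~\ref{thm:C}. It vanishes on cycles that come from $\famD_B$, because those restrict to multiples of $h^m$ in $\CH^m(X_b)$.

We use absolute Hodge cohomology \cite{Beilinson},
\[
	H^k_{\abs}(Y, m) = \Hom \bigl( \QQ, R\Gamma(Y)(m)[k] \bigr),
\]
taken in the derived category of polarizable mixed Hodge structures. It has versions for pairs and with supports, and it receives cycle classes that are compatible with pullback and proper pushforward. We need the following form of the Lefschetz and Abel--Jacobi theorems for divisors \cite[\S3]{Jannsen1}, \cite[\S3]{Saito-HC}. If $Y$ is smooth and $A \subseteq Y$ is closed of pure codimension $m-1$, then the cycle class
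\begin{equation} \label{eq:divisors}
	\CH_{\dim A - 1}(A) \to H^{2m}_{\abs,A}(Y, m)
\end{equation}
is an isomorphism.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Surjectivity follows from Proposition~\ref{prop:existence}, since $\zeta$ is a multiple of $h^m$.

For injectivity, let $z$ be a cycle on $\famV_B$ with $\nu_z = 0$. After subtracting a multiple of $h \cdot \famD_B \cdot \famX_B$, we may assume that $\deg z_b = 0$. In the derived category of mixed Hodge modules on $B$, the object $f_{\ast} \QQ$ is the direct sum of $\shH_{\QQ}(-m)[1-2m]$ and the objects $\QQ(-i)[-2i]$ for $0 \leq i \leq 2m-1$. The latter are embedded by $h^i$, and split off by $d^{-1} f_{\ast}(h^{2m-1-i} \cdot -)$. Accordingly,
\[
	H^{2m}_{\abs}(\famX_B, m) = \NF(B) \oplus \bigoplus_{i=0}^{2m-1} H^{2m-2i}_{\abs}(B, m-i).
\]
The components of $\cl(z)$ are $\nu_z$ and the classes of the cycles $d^{-1} f_{\ast}(h^{2m-1-i} z)$, which have codimension $m-i$ in $B$. These cycles are zero for $i \geq m$, and they become zero for $i < m$ after shrinking $B$. So we may assume that $\cl(z) = 0$.

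The class of $z$ with supports in $\famV_B$ is then the boundary of an element
\[
	\xi \in H^{2m-1}_{\abs}(\famX_B - \famD_B, m).
\]
By Theorem~\ref{thm:A}, the absolute Hodge cohomology of the pair $(W_B - \famD_B, \famX_B - \famD_B)$ vanishes in degree $2m$. Hence $\xi$ extends to $W_B - \famD_B$. By \eqref{eq:divisors}, the boundary of the extension is the class of a cycle $z'$ on $\famD_B$. Now $z$ and $z' \cdot \famX_B$ have the same class with supports in $\famV_B$. By \eqref{eq:divisors} again, they are equal in the Chow group of $\famV_B$.
\end{proof}

\subsection{The image of the Abel--Jacobi map}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $Z$ be the smallest subvariety defined over $\Qb$ that contains $[X]$. It is irreducible, of codimension at most $\eps d^{\,m+2}$. Choose $Z_0$ and $\famD$ over $\Qb$, with $j = m-1$. Then $[X] \in Z_0$ by the minimality of $Z$. Let $V$ be the fiber of $\famV$ at $[X]$.

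A homologically trivial cycle $y$ on $X$ is defined over a finitely generated extension of $\Qb$. It therefore spreads out to a family of cycles over a variety $B$ that is defined over $\Qb$ and smooth over $Z_0$, and $y$ is the member at a point $b \in B(\CC)$ over $[X]$. By Theorem~\ref{thm:C}, the normal function of this family is $\nu_z$, for a cycle $z$ on $\famV_B$ with rational coefficients. As before, we may assume that $z$ has degree zero on the fibers. Its restriction $z_b$ is supported on $V$, and it has the same Abel--Jacobi invariant as $y$, up to torsion.

Finally, $\CH_{m-1}(V)$ is a quotient of the rational Picard group of a resolution of $V$. It is therefore finite-dimensional modulo algebraic equivalence.
\end{proof}

\section{Examples} \label{sec:examples}

\subsection{Threefolds through a fixed surface}

Let $D \subseteq \PP^4$ be a smooth hypersurface of degree $a \leq d/64$, with equation $P$. Let $V \subseteq D$ be a smooth surface, cut out by a form $F_0$ of degree $d$. Let $Z_0$ be the set of smooth threefolds with equation in $F_0 + P \cdot S_{d-a}$. Its codimension in $\PP_d$ is of order $a d^3$.

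Here $\shT$ contains $P \cdot S_{d-a}$, and so $P$ is a conductor. Proposition~\ref{prop:vanishing} and the proof of Theorem~\ref{thm:C} therefore apply with $\famD = D \times Z_0$. We have $\Pic(D) = \ZZ h$ and $H^1(V) = 0$. It follows that
\[
	\NF(B) \simeq \Pic(V)_{\QQ} / \QQ h
\]
for every smooth morphism $B \to Z_0$ with $B$ connected. For instance, let $a = 1$, and let $V$ be the Fermat surface of degree $d$ prime to $6$. Its Picard number is $3(d-1)(d-2) + 1$ \cite{AS}. The group of normal functions thus has rank exactly $3(d-1)(d-2)$, and this remains true on every finite cover of the base.

\subsection{Covers of the quintic}

Let $X_0 \subseteq \PP^4$ be a very general quintic threefold, with equation $F_0$. For $d = 5a$, consider the threefolds
\[
	X = \{ F_0(G_0, \dotsc, G_4) = 0 \},
\]
where $G_0, \dotsc, G_4$ are general forms of degree $a$. They are smooth. By varying $G_0$ alone, we see that they form a family of dimension at least $\binom{a+4}{4} - 1$, which is asymptotic to $5^{-4} \dim \PP_d$. Each of them has a finite surjective map $g \colon X \to X_0$.

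The pullback of the holomorphic $3$-form on $X_0$ gives a class on the total space of the family. On each fiber, this class is nonzero on every dense open subset, and it does not come from an open subset of $\PP^4$. So the conclusion of Theorem~\ref{thm:A} fails for this family.

Moreover, $g_{\ast} g^{\ast}$ is multiplication by $\deg g$, and $J_{\mathrm{alg}} = 0$ for $X_0$. By Clemens' theorem \cite{Clemens}, the image of the Griffiths group of $X$ in $J^3(X)/J_{\mathrm{alg}}$ therefore has infinite rank. So the conclusion of Theorem~\ref{thm:D} fails as well. Proving Conjecture~\ref{conj:P} for such families will require cycles that do not lie on a single surface.

\end{document}
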